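\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\codim}{codim}

\title{Edge-isoperimetric stability in the cube at all scales,\\
and a conjecture of Kahn, Kalai and Ellis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a subset of the discrete cube with density $\mu$ and edge boundary at most $|A|(\log_2(1/\mu)+K)$. Keevash and Long, and independently Keller and Lifshitz, showed that $A$ is close to a union of subcubes whose number is doubly exponential in a power of $K$. We show that the optimal form of this result is one point of a general trade-off. For every $t\ge1$, the set $A$ has a partition of entropy at most $2^{O(t)}K$ whose parts lie in subcubes with average logarithmic density at least $-K/t$. This is optimal up to the constant in the exponent. It follows that singly exponentially many subcubes, of total size $2^{\eta K}|A|$, cover most of $A$, for any fixed $\eta>0$. It also proves Ellis's strengthening of the isoperimetric conjecture of Kahn and Kalai for the uniform measure: a set whose boundary is within a constant factor of $|A|\log_2(1/\mu)$ has density at least $\sqrt\mu$ in a subcube of codimension $O(\log(1/\mu))$.
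\end{abstract}

\section{Introduction}

Let $Q_n=\{-1,1\}^n$ be the discrete cube. Logarithms are to base $2$, and implied constants are absolute unless indicated. For nonempty $A\subseteq Q_n$, let $\mu=\mu(A)=|A|/2^n$ and let $\partial A$ be the set of edges leaving $A$. The \emph{excess} of $A$ is
\[
K(A)=\frac{|\partial A|}{|A|}-\log\frac1\mu .
\]
The edge-isoperimetric inequality \cite{Harper} says that $K(A)\ge0$. Equality holds for subcubes.

\subsection{Previous results}

Ellis \cite{Ellis} showed that a set of small excess is close to one subcube; see also \cite{EKL}. Keevash and Long \cite{KeLo} proved that if $K(A)\le K$, then there are disjoint subcubes $C_1,\dots,C_L$ with
\begin{equation}\label{eq:old}
|A\,\triangle\,(C_1\cup\dots\cup C_L)|\le\eps|A|
\end{equation}
and $\log L\le 2^{O((K/\eps)^2)}$. The best previous result is due to Keller and Lifshitz \cite{KL}, who obtained $\log L\le2^{O(K/\eps)}$. They also showed that, for approximation in the sense of \eqref{eq:old}, this dependence on $K$ is optimal.

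When $K$ is of order $\log(1/\mu)$, these theorems give no more than Friedgut's junta theorem \cite{Friedgut}. That range is the subject of the following conjecture.

\medskip
\noindent\textbf{Conjecture} (Ellis \cite[Conjecture 3.3]{Ellis}). \emph{For every $M$ there are $M',\gamma>0$ such that, if $0<\mu<1$ and $|\partial A|\le M|A|\log(1/\mu)$, then $A$ has density at least $(1+\gamma)\mu$ in a subcube of codimension at most $M'\log(1/\mu)$.}
\medskip

Kahn and Kalai \cite[Conjecture 4.1(a)]{KK} had conjectured this for increasing sets and general biased measures. Keevash, Lifshitz, Long and Minzer \cite{KLLM} proved a variant that is effective for small bias. For the uniform measure their bound on the density is $\mu^{O(M)}$, which is not an increase. Kahn and Kalai also conjectured that an increasing $A$ of this kind is close to a union of subcubes of codimension $O_M(\log(1/\mu))$, and this was disproved in \cite{KL}. The recent proofs of Friedgut's DNF conjecture \cite{LM,FM} handle arbitrary bias, but for the uniform measure their width bounds do not improve on the junta theorem.

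\subsection{New results}

\begin{thm}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $\emptyset\ne A\subseteq Q_n$ satisfy $K(A)\le K$, and let $t\ge1$. Then there are a partition of $A$ into nonempty sets $A_j$ and subcubes $C_j\supseteq A_j$ such that, with weights $p_j=|A_j|/|A|$,
\begin{enumerate}
\item[(a)] $\displaystyle\sum_jp_j\log\frac{|C_j|}{|A_j|}\le \frac Kt$;
\item[(b)] $\displaystyle\sum_jp_j\log\frac1{p_j}\le 2^{ct}K$;
\item[(c)] the indices $j$ for which $C_j$ meets some $C_k$ with $k\ne j$ have total weight at most $K/t$.
\end{enumerate}
\end{thm}

The point is that the bound in (b) is \emph{linear} in $K$ for each fixed $t$. It is optimal up to the value of $c$ (Proposition \ref{prop:sharp}). In the language of \cite{KeLo,KL}, the theorem gives the following.

\begin{cor}\label{cor:cover}
Let $K(A)\le K$, $0<\eps<1$ and $R>0$. Then all but at most $\eps|A|$ points of $A$ can be covered by $L$ subcubes of total size at most $2^R|A|$, in each of which $A$ has density at least $2^{-R}$, where
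\[
\log L\le \frac K\eps\,2^{O(1+K/(\eps R))}.
\]
For $R=1$ the subcubes can be chosen to be disjoint and to satisfy \eqref{eq:old}.
\end{cor}

The case $R=1$ is the Keevash--Long theorem with the Keller--Lifshitz bound. As $R$ grows, the top exponent is divided by $R$. For $R=\eta K$ with $\eta,\eps$ fixed, the number of subcubes drops from $2^{2^{O(K)}}$ to $2^{O(K)}$. All losses are then polynomial in $2^K$, in analogy with the polynomial Freiman--Ruzsa theorem.

\begin{cor}\label{cor:KKE}
Let $M\ge1$ and $0<\delta,\eps<1$. Suppose that $0<\mu<1$ and $|\partial A|\le M|A|\log(1/\mu)$. Then all but at most $\eps|A|$ points of $A$ can be covered by subcubes of total measure at most $\mu^{1-\delta}$, each satisfying
\[
\codim C\le 2^{O(M/(\eps\delta))}\log\frac1\mu,\qquad \frac{|A\cap C|}{|C|}\ge\mu^{\delta}.
\]
In particular Ellis's conjecture holds, with $M'=2^{O(M)}$ and $\gamma=e^{-M}/2$.
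\end{cor}

Thus the approximation conjecture disproved in \cite{KL} becomes true, for the uniform measure, if the union may be larger than $A$ by a factor $\mu^{-\delta}$.

For the biased version, let $\mu_p$ be the product measure in which each coordinate is $1$ with probability $p$. Let $x^{\oplus i}$ be $x$ with coordinate $i$ flipped, and put $I_p(A)=\sum_i\mu_p\{x:\one_A(x)\ne\one_A(x^{\oplus i})\}$.

\begin{cor}\label{cor:biased}
Let $0<p\le1/2$, $M\ge1$, $0<\delta<1$ and $\mu=\mu_p(A)\in(0,1)$. If $pI_p(A)\le M\mu\log_p\mu$, then $\mu\le1-e^{-6M}$, and $\mu_p(A\mid C)\ge\mu^\delta$ for some subcube $C$ of codimension at most $2^{O(M/\delta)}\log(1/\mu)$. If $A$ is increasing, all fixed coordinates of $C$ can be taken to be $1$.
\end{cor}

The hypothesis in \cite[Conjecture 4.1(a)]{KK} is weaker by a factor $\log(1/p)$. So Corollary \ref{cor:biased} proves that conjecture for $p\in[p_0,1/2]$, for every fixed $p_0>0$. We do not prove it with constants uniform as $p\to0$.

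\subsection{Method}

We work with a random subcube containing a uniform point of $A$. Section \ref{sec:coarse} constructs one for which the analogues of (a) and (b) are both $O(K)$. The main step, in Section \ref{sec:fine}, gains the factor $t$. It eliminates coordinates one at a time, replacing each coordinate of small influence by a rare random flag. Revealing the flag costs no more than revealing the coordinate, as measured by a suitable convex energy, but the flag carries a lot of Shannon information. Section \ref{sec:round} joins the two constructions and removes the randomness.

Several ingredients have known sources. The excess is Han's dual total correlation \cite{Han} of the uniform measure on $A$, and Austin \cite{Austin} used that quantity to decompose measures. Estimating the entropy of a squared martingale difference is an idea of Falik and Samorodnitsky \cite{FS}. Section \ref{sec:round} uses the Gibbs channels of rate-distortion theory \cite{CT} and a greedy rule like that of Halperin and Karp \cite{HK}. Splitting on influential coordinates, in Section \ref{sec:proof}, follows \cite{KeLo,KL}. Besides standard facts about entropy \cite{CT}, the only outside result we use is Talagrand's inequality \eqref{eq:tal}.

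\section{Preliminaries}

We write $H$ for entropy, $I$ for mutual information and $h$ for the binary entropy function. We use the standard inequality
\begin{equation}\label{eq:h}
h\Big(\frac{1+u}2\Big)\ge1-u^2\qquad(|u|\le1).
\end{equation}
We write $X_{<i}=(X_1,\dots,X_{i-1})$, and $X_{-i}$ for $X$ with coordinate $i$ omitted.

\subsection{The excess}

For $x\in A$ let $S(x)=\{i:x^{\oplus i}\notin A\}$. Let $X$ be uniform on $A$, and put $b_i=b_i(A)=\Pb(i\in S(X))$. Then
\[
\E[X_i\mid X_{-i}]=X_i\one_{i\in S(X)},\qquad H(X_i\mid X_{-i})=1-b_i,\qquad \sum_ib_i=\frac{|\partial A|}{|A|}.
\]
If $e(A)$ is the number of edges inside $A$, it follows that
\begin{equation}\label{eq:K}
K(A)=\log|A|-\frac{2e(A)}{|A|}=\sum_i\big(H(X_i\mid X_{<i})-H(X_i\mid X_{-i})\big).
\end{equation}
In particular $K(A)\ge0$, and $K(A)$ is the same in every subcube containing $A$.

\begin{lem}\label{lem:split}
Fix $i$ and let $A_\pm=\{x\in A:x_i=\pm1\}$. Then
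\[
K(A)-\E K(A_{X_i})\ge\frac{b_i}{1+b_i}H(X_i).
\]
\end{lem}

\begin{proof}
There are $(1-b_i)|A|/2$ edges of $A$ in direction $i$. By \eqref{eq:K}, the left side therefore equals $H(X_i)-(1-b_i)$. Since $|\E X_i|\le b_i$, inequality \eqref{eq:h} gives $1-b_i\le H(X_i)/(1+b_i)$.
\end{proof}

\subsection{Enclosures}

Let $X$ be a random point of $Q_n$ with an arbitrary law, and put $D(X)=n-H(X)\ge0$. An \emph{enclosure} of $X$ is a random subcube $C$, jointly distributed with $X$, such that $X\in C$ almost surely. Its \emph{information} and \emph{loss} are
\[
\iota(C)=I(X;C),\qquad \ell(C)=\E\log|C|-H(X\mid C).
\]
Both are nonnegative, and
\begin{equation}\label{eq:identity}
\iota(C)=\ell(C)+\E\codim C-D(X).
\end{equation}
If $X$ is uniform on $A$ and $C$ is a function of $X$, then the fibres of $C$ partition $A$. In that case $\ell(C)$ and $\iota(C)$ are the sums in Theorem \ref{thm:main}(a) and (b).

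We use three operations, whose stated properties follow from the chain rule and the fact that conditioning reduces entropy. Write $X=(X',X_n)$.

\begin{description}
\item[Gluing.] Let $Z$ be a finite random variable. Suppose that for each value $z$ we have an enclosure $C_z$ of the law of $X$ given $Z=z$. Using $C_z$ on the event $Z=z$ gives an enclosure $C$ of $X$ with
\[
\iota(C)\le I(X;Z)+\sum_z\Pb(Z=z)\iota(C_z),\qquad \ell(C)\le\sum_z\Pb(Z=z)\ell(C_z).
\]
\item[Fixing $X_n$.] Given enclosures $C'_z$ of the laws of $X'$ given $X_n=z$, glue the subcubes $C'_z\times\{z\}$. Compared with the averages over $z$, the information rises by at most $H(X_n)$, the loss does not rise, and the expected codimension rises by $1$.
\item[Freeing $X_n$.] Given an enclosure $C'$ of $X'$, sample it conditionally independently of $X_n$ given $X'$, and put $C=C'\times\{-1,1\}$. The information and codimension are unchanged, and the loss rises by $1-H(X_n\mid X')$.
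\end{description}

\section{A coarse enclosure}\label{sec:coarse}

In this section $X$ is uniform on $A$.

\begin{lem}\label{lem:coarse}
There is an enclosure $C$ of $X$ with $\iota(C)+\ell(C)\le3K(A)$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $b=b_n$, and regard the two sections $A_\pm$ in direction $n$ as subsets of $Q_{n-1}$.

If $b\ge1/2$, apply induction to the nonempty sections and fix $X_n$. By Lemma \ref{lem:split},
\[
\iota(C)+\ell(C)\le H(X_n)+3\E K(A_{X_n})\le3K(A).
\]

Suppose $b<1/2$. Let $B_0=A_+\cap A_-$ and $B_1=A_+\cup A_-$. These sets have sizes $(1-b)|A|/2$ and $(1+b)|A|/2$. Let $Z$ be a fresh fair bit if $X'\in B_0$, and let $Z=1$ otherwise. Given $Z=z$, the point $X'$ is uniform on $B_z$. By \eqref{eq:h},
\[
g:=I(X';Z)=h\Big(\frac{1+b}2\Big)-(1-b)\ge b-b^2\ge\frac b2 .
\]
Checking each edge of $Q_{n-1}$ separately gives
\[
e(B_0)+e(B_1)\ge e(A_+)+e(A_-)=e(A)-(1-b)|A|/2 .
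\]
Hence \eqref{eq:K} gives $\E K(B_Z)\le K(A)-H(Z)+(1-b)=K(A)-g$. Apply induction to $B_0$ and $B_1$, glue along $Z$, and free $X_n$. The result satisfies
\[
\iota(C)+\ell(C)\le 3(K(A)-g)+g+b\le3K(A).\qedhere
\]
\end{proof}

Since $H(X\mid C)\le\E\log|A\cap C|$, the lemma already gives a subcube $F$ with
\[
|A\cap F|^2\ge2^{-3K(A)}|A||F|.
\]

Let $\Fix(C)$ be the set of fixed coordinates of $C$. For a good enclosure, this set is close to $S(X)$.

\begin{lem}\label{lem:sens}
Every enclosure $C$ of $X$ satisfies
\[
\E|\Fix(C)\,\triangle\, S(X)|\le5\big(K(A)+\iota(C)+\ell(C)\big).
\]
\end{lem}

\begin{proof}
Put
\[
u_i=\E[X_i\mid X_{-i}],\quad m_i=\E[X_i\mid X_{<i}],\quad m_i'=\E[X_i\mid X_{<i},C],\quad v_i=X_i\one_{i\in\Fix(C)}.
\]
Let $d(a\|a')$ be the relative entropy between random signs with means $a$ and $a'$. By \eqref{eq:K} and the chain rule,
\[
\sum_i\E\, d(u_i\|m_i)=K(A),\qquad \sum_i\E\, d(m'_i\|m_i)=\iota(C),\qquad \sum_i\E\, d(m'_i\|v_i)=\ell(C).
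\]
Pinsker's inequality says that $(a-a')^2\le(2\ln2)\,d(a\|a')$. Also $(u_i-v_i)^2$ is the indicator of $i\in\Fix(C)\triangle S(X)$, and
\[
(u_i-v_i)^2\le3\big((u_i-m_i)^2+(m_i-m_i')^2+(m_i'-v_i)^2\big).
\]
Sum over $i$, take expectations and use $6\ln2<5$.
\end{proof}

\section{Trading loss for codimension}\label{sec:fine}

For $|u|\le1$ define
\[
\phi(u)=1-\sqrt{1-u^2}+|u|^{3/2},\qquad\text{so that}\qquad u^2\le|u|^{3/2}\le\phi(u)\le2|u|.
\]
The \emph{energy} of an arbitrary random point $X$ of $Q_n$ is
\[
\cE(X)=\sum_{i=1}^n\E\,\phi\big(\E[X_i\mid X_{-i}]\big).
\]
If $X$ has law $\nu$, then $\phi(u)\le2|u|$ gives
\begin{equation}\label{eq:L1}
\cE(X)\le2\sum_{\text{edges }xy}|\nu(x)-\nu(y)|.
\end{equation}

\begin{prop}\label{prop:fine}
Let $t\ge1$ and $\tau=2^{-4100t}$. Every random point $X$ of $Q_n$ has an enclosure $C$ with
\[
t\,\ell(C)+\tau\,\E\codim C\le2\cE(X)-D(X).
\]
\end{prop}

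The function $\phi$ is chosen to be much larger than $u^2$ near $0$ while satisfying the following comparison. Put $\kappa=2^{-12}$.

\begin{lem}\label{lem:flag}
Let $B$ be a random sign and let $m_+,m_-\in[-1,1]$. Let $Y\in\{-1,1\}$ and $Z\in\{0,1\}$ satisfy $\E[Y\mid B]=m_B$ and $\Pb(Z=1\mid B)=\kappa m_B^2$. Then
\[
\E\,\phi(\E[B\mid Z])\le\E\,\phi(\E[B\mid Y]).
\]
\end{lem}

\begin{proof}
Put $u=\E B$, $s=1-u^2$ and $\Delta=|m_+-m_-|$. We may assume $s>0$.

\emph{A general observation.} Let $V$ be a finite random variable with laws $P_\pm$ given $B=\pm1$. Its law is $P=\frac{1+u}2P_++\frac{1-u}2P_-$. Set
\[
\xi=\E[B\mid V]-u,\qquad \rho=\sum_v\Big(\sqrt{P_+(v)}-\sqrt{P_-(v)}\Big)^2,\qquad \Gamma(V)=\E\phi(u+\xi)-\phi(u).
\]
We must show that $\Gamma(Z)\le\Gamma(Y)$. Bayes' rule gives
\begin{equation}\label{eq:bayes}
\xi=\frac{s\,(P_+(V)-P_-(V))}{2P(V)},\qquad \sqrt{1-(u+\xi)^2}=\frac{\sqrt{sP_+(V)P_-(V)}}{P(V)}.
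\end{equation}
By Cauchy--Schwarz, $(\sqrt{P_+}+\sqrt{P_-})^2\le4P/s$, so
\begin{equation}\label{eq:var}
\E\xi^2\le s\rho .
\end{equation}
Since $\E\xi=0$, equation \eqref{eq:bayes} and Taylor's formula for $|u|^{3/2}$ give
\begin{equation}\label{eq:gain}
\Gamma(V)=\tfrac12\sqrt s\,\rho+\E\beta(\xi),\qquad \beta(\xi)=\tfrac34\,\xi^2\int_0^1\frac{1-r}{|u+r\xi|^{1/2}}\,dr,
\end{equation}
where $\beta(0)=0$.

For $v\ge0$ let $G(v)=\min(v|u|^{-1/2},v^{3/4})$, read as $v^{3/4}$ if $u=0$. This function is increasing and concave, and $G(av)\le a^{3/4}G(v)$ for $0\le a\le1$. We claim that
\begin{equation}\label{eq:beta}
\tfrac14G(\xi^2)\le\beta(\xi)\le3G(\xi^2).
\end{equation}
Assume $\xi\neq0$ and let $\omega=\max(|u|,|\xi|)$, so that $G(\xi^2)=\xi^2/\sqrt\omega$. The lower bound follows from $|u+r\xi|\le2\omega$. For the upper bound it suffices to show that the integral in \eqref{eq:gain} is at most $4/\sqrt\omega$. If $|u|\ge2|\xi|$, this follows from $|u+r\xi|\ge\omega/2$. Otherwise $\omega\le2|\xi|$, and the integral is at most
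\[
|\xi|^{-1/2}\int_{-1/2}^{1/2}|r|^{-1/2}\,dr=2\sqrt2\,|\xi|^{-1/2}\le4/\sqrt\omega .
\]

\emph{The observation $Y$.} Here $|P_+(v)-P_-(v)|=\Delta/2$ for both values of $v$. Thus $\rho\ge\Delta^2/8$, and $|\xi|\ge s\Delta/4$ by \eqref{eq:bayes}. So
\[
\Gamma(Y)\ge\tfrac1{16}\sqrt s\,\Delta^2+\tfrac14G(s^2\Delta^2/16).
\]

\emph{The observation $Z$.} The maps $m\mapsto\sqrt{\kappa m^2}$ and $m\mapsto\sqrt{1-\kappa m^2}$ are $\sqrt\kappa$-Lipschitz on $[-1,1]$, so $\rho\le2\kappa\Delta^2$. By \eqref{eq:var}--\eqref{eq:beta} and Jensen's inequality,
\[
\Gamma(Z)\le\kappa\sqrt s\,\Delta^2+3G(2\kappa s\Delta^2).
\]

If $|u|\ge1/2$, then $G(v)\le\sqrt2\,v$, and so $\Gamma(Z)\le10\kappa\sqrt s\,\Delta^2\le\Gamma(Y)$. If $|u|<1/2$, then $s\ge1/2$, so $2\kappa s\Delta^2\le2^{-6}\cdot s^2\Delta^2/16$. Since $3\cdot2^{-9/2}<1/4$, comparing the two bounds term by term gives $\Gamma(Z)\le\Gamma(Y)$.
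\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fine}]
We use induction on $n$, the case $n=0$ being trivial. Write $\Phi=2\cE-D$. For a finite random variable $Z$, let $\cE(X'\mid Z)$, $D(X'\mid Z)$ and $\Phi(X'\mid Z)$ denote the averages of these functionals over the conditional laws of $X'\in Q_{n-1}$. Put
\[
m=\E[X_n\mid X'],\qquad d=1-H(X_n\mid X'),\qquad q=\E m^2,\qquad \eta=\E\phi(m).
\]
By \eqref{eq:h}, we have $d\le q\le\E|m|^{3/2}\le\eta$. Moreover
\[
\cE(X)=\eta+\cE(X'\mid X_n),\qquad D(X)=d+D(X'\mid Z)-I(X';Z).
\]
Hence every $Z$ with $\cE(X'\mid Z)\le\cE(X'\mid X_n)$ satisfies
\begin{equation}\label{eq:drop}
\Phi(X)\ge\Phi(X'\mid Z)+\eta+I(X';Z).
\end{equation}

\emph{Case 1: $\eta\ge\tau$.} Apply induction to the laws of $X'$ given $X_n$, and fix $X_n$. By \eqref{eq:drop} with $Z=X_n$,
\[
t\ell(C)+\tau\E\codim C\le\Phi(X'\mid X_n)+\tau\le\Phi(X).
\]

\emph{Case 2: $\eta<\tau$.} Let $Z\in\{0,1\}$ satisfy $\Pb(Z=1\mid X)=\kappa m^2$. For each $i<n$, condition on all coordinates of $X'$ other than $X_i$, and apply Lemma \ref{lem:flag} with $B=X_i$ and $Y=X_n$. Averaging and summing over $i$ gives $\cE(X'\mid Z)\le\cE(X'\mid X_n)$, so \eqref{eq:drop} holds.

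Apply induction to the laws of $X'$ given $Z$, glue along $Z$, and free $X_n$. Then
\[
t\ell(C)+\tau\E\codim C\le\Phi(X'\mid Z)+td .
\]
Since $d\le q$, it remains to prove that $tq\le\eta+I(X';Z)$.

This is clear if $\eta\ge tq$, so assume $\eta<tq$. Jensen's inequality for the probability measure with density $m^2/q$ gives
\[
\E\Big[\frac{m^2}q\log m^2\Big]=-4\,\E\Big[\frac{m^2}q\log|m|^{-1/2}\Big]\ge-4\log\frac{\E|m|^{3/2}}q\ge-4\log t .
\]
Now
\[
I(X';Z)=\E\Big[\kappa m^2\log\frac{m^2}q\Big]+\E\Big[(1-\kappa m^2)\log\frac{1-\kappa m^2}{1-\kappa q}\Big],
\]
and the second term is nonnegative by convexity of $x\log x$. As $q\le\eta<\tau$, we conclude that
\[
I(X';Z)\ge\kappa q\Big(\log\frac1\tau-4\log t\Big)\ge2^{-12}q\,(4100t-4t)=tq.\qedhere
\]
\end{proof}

\section{Smoothing and rounding}\label{sec:round}

From now on $X$ is uniform on $A$. Its energy is $2|\partial A|/|A|$, which may be far larger than $K(A)$. We therefore apply Proposition \ref{prop:fine} inside the subcubes of a coarse enclosure, after modifying that enclosure to make the conditional energies small.

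Fix $0<\lambda\le1$ and put $\sigma=1/(1+\lambda)$. Since $\ell(C)=\iota(C)+\E\log(|C|/|A|)$, we have
\[
J(C):=\sigma\big(\lambda\iota(C)+\ell(C)\big)=\iota(C)+\sigma\,\E\log\frac{|C|}{|A|}.
\]
Given an enclosure $C$, define for subcubes $F$ and points $x\in A$
\[
w(F)=\Pb(C=F)\Big(\frac{|A|}{|F|}\Big)^{\sigma},\qquad W(x)=\sum_{F\ni x}w(F)>0 .
\]
With $P(F\mid x)=\Pb(C=F\mid X=x)$, the log-sum inequality gives
\begin{equation}\label{eq:gibbs}
J(C)=\E\log\frac{P(C\mid X)}{w(C)}\ge\E\log\frac1{W(X)}.
\end{equation}

\begin{lem}[Smoothing]\label{lem:smooth}
There is an enclosure $\widetilde C$ of $X$ with $\iota(\widetilde C)\le3K(A)$ and
\[
\sum_F\Pb(\widetilde C=F)\,\cE_F\le40K(A).
\]
Here $\cE_F$ is the energy of the law $\nu_F$ of $X$ given $\widetilde C=F$, computed in the cube $F$, that is, using only the free coordinates of $F$.
\end{lem}

\begin{proof}
Take $C$ from Lemma \ref{lem:coarse} and $\lambda=1$. Define $\widetilde C$ by the conditional probabilities
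\[
\widetilde P(F\mid x)=\one_{x\in F}\,w(F)/W(x).
\]
Let $\pi$ be the law of $C$. Nonnegativity of relative entropy gives $\iota(\widetilde C)\le\E\log\big(\widetilde P(\widetilde C\mid X)/\pi(\widetilde C)\big)$. Hence $J(\widetilde C)\le\E\log(1/W(X))\le J(C)$ by \eqref{eq:gibbs}. Thus $\iota(\widetilde C)+\ell(\widetilde C)\le3K(A)$, and Lemma \ref{lem:sens} gives
\begin{equation}\label{eq:20}
\E|\Fix(\widetilde C)\,\triangle\, S(X)|\le20K(A).
\end{equation}

For adjacent $x,y$, let $a(x,y)=\Pb(y\in\widetilde C\mid X=x)$ if $x\in A$, and $a(x,y)=0$ otherwise. For $F\ni x,y$, the difference $\Pb(X=x,\widetilde C=F)-\Pb(X=y,\widetilde C=F)$ is $w(F)$ times a number that does not depend on $F$. Therefore
\begin{align*}
|A|\sum_{F\ni x,y}\Pb(\widetilde C=F)\,|\nu_F(x)-\nu_F(y)|&=|a(x,y)-a(y,x)|\\
&\le|a(x,y)-\one_{x,y\in A}|+|a(y,x)-\one_{x,y\in A}| .
\end{align*}
Let $y=x^{\oplus i}$. The term $|a(x,y)-\one_{x,y\in A}|$ is zero if $x\notin A$. If $x\in A$, it equals $\Pb(i\in\Fix(\widetilde C)\triangle S(X)\mid X=x)$. Now sum over all edges and use \eqref{eq:L1} and \eqref{eq:20}.
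\end{proof}

\begin{lem}[Rounding]\label{lem:round}
For every enclosure $C$ of $X$ and every $0<\lambda\le1$, there is an enclosure $\widehat C$ which is a function of $X$ and satisfies
\[
\lambda\iota(\widehat C)+\ell(\widehat C)\le2\big(\lambda\iota(C)+\ell(C)\big)+10 .
\]
\end{lem}

\begin{proof}
Let $N=|A|$ and $U_1=A$. While $U_k\ne\emptyset$, choose a subcube $F_k$ maximising $|F_k\cap U_k|/|F_k|^\sigma$, and put $A_k=F_k\cap U_k$ and $U_{k+1}=U_k\setminus A_k$. The sets $A_k$ are nonempty and the subcubes $F_k$ are distinct. Let $\widehat C=F_k$ on $A_k$. Then
\[
J(\widehat C)=\sum_k\frac{|A_k|}N\log\frac1{g_k},\qquad\text{where } g_k=\frac{|A_k|}N\Big(\frac N{|F_k|}\Big)^\sigma .
\]
A maximum is at least the average under the law of $C$, so
\[
g_k\ge\frac1N\sum_Fw(F)|F\cap U_k|=\frac1N\sum_{x\in U_k}W(x).
\]

Let $y_1\ge\dots\ge y_N$ be the numbers $\max(0,\log(1/W(x)))$, $x\in A$. Any set of at least $r$ points of $A$ contains at least $r/2$ points with $W(x)\ge2^{-y_{\lceil r/2\rceil}}$. List the points of $A$ in decreasing order of the index of their part. If the $r$th point lies in $A_k$, then $|U_k|\ge r$, and so $g_k\ge\frac r{2N}2^{-y_{\lceil r/2\rceil}}$. Using $N!\ge(N/e)^N$, we get
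\[
J(\widehat C)\le\frac1N\sum_{r=1}^N\Big(\log\frac{2N}r+y_{\lceil r/2\rceil}\Big)\le3+\frac2N\sum_{r=1}^Ny_r .
\]

Since $|A\cap F|\le|F|^\sigma N^{1-\sigma}$, we have $\E W(X)\le1$. Also $\max(0,\log(1/W))\le\log(1/W)+W$. So \eqref{eq:gibbs} gives $\frac1N\sum_ry_r\le J(C)+1$. Thus $J(\widehat C)\le2J(C)+5$. Multiply by $1+\lambda\le2$.
\end{proof}

We can now prove parts (a) and (b) of the main theorem when the excess is large.

\begin{prop}\label{prop:large}
Let $1\le t\le K(A)$ and $\tau=2^{-4100t}$. There is an enclosure $\widehat C$, which is a function of $X$, with
\[
\ell(\widehat C)\le336K(A)/t,\qquad \iota(\widehat C)\le336K(A)/\tau .
\]
\end{prop}

\begin{proof}
Write $K=K(A)$ and take $\widetilde C$ from Lemma \ref{lem:smooth}. For each value $F$ of $\widetilde C$, apply Proposition \ref{prop:fine} to $\nu_F$ inside $F$. This gives an enclosure $C_F$ with $\ell(C_F)\le2\cE_F/t$. By \eqref{eq:identity} and $\tau\le t$, it also has $\iota(C_F)\le2\cE_F/\tau$. Gluing along $\widetilde C$ gives an enclosure $C$ of $X$ with
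\[
\ell(C)\le80K/t,\qquad\iota(C)\le3K+80K/\tau\le83K/\tau .
\]
Lemma \ref{lem:round} with $\lambda=\tau/t$ now gives $\lambda\iota(\widehat C)+\ell(\widehat C)\le326K/t+10\le336K/t$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The influence of coordinate $i$ on $\one_A$ is $2\mu b_i$. Talagrand's inequality \cite{Tal} states that, for an absolute constant $c_0>0$,
\begin{equation}\label{eq:tal}
\sum_{i:\,b_i>0}\frac{2\mu b_i}{1-\log(2\mu b_i)}\ge c_0\,\mu(1-\mu).
\end{equation}
Put $c_1=\max(9,348/c_0)$. The next lemma is a form of the influential-coordinate lemma of \cite{KL}. We derive it from Section \ref{sec:coarse}.

\begin{lem}\label{lem:small}
Let $t\ge1$ and $\theta=2^{-c_1t}$. If $K(A)\le t$ and $b_i(A)\le\theta$ for all $i$, then $\log(1/\mu)\le K(A)/t$.
\end{lem}

\begin{proof}
Write $K=K(A)$ and take $C$ from Lemma \ref{lem:coarse}. Lemma \ref{lem:sens} gives $\E|\Fix(C)\setminus S(X)|\le20K$. Also $\E\log(|C|/|A\cap C|)\le\ell(C)\le3K$.

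Let $\mathcal B$ be the event $|\Fix(C)\cap S(X)|>|\Fix(C)|/2$. Under the product of the laws of $X$ and $C$, this event has probability at most $2\theta$, by Markov's inequality. The data processing inequality therefore gives $\iota(C)\ge\Pb(\mathcal B)\log\frac1{2\theta}-1$, so
\[
\Pb(\mathcal B)\le\frac{3t+1}{c_1t-1}\le\frac12 .
\]
Outside $\mathcal B$ we have
\[
\log\frac1\mu\le|\Fix(C)|+\log\frac{|C|}{|A\cap C|}\le2|\Fix(C)\setminus S(X)|+\log\frac{|C|}{|A\cap C|}.
\]
The last expression is always nonnegative and has mean at most $43K$. Hence $\log(1/\mu)\le86K$, and so $\sum_ib_i\le87K$.

Every denominator in \eqref{eq:tal} is at least $c_1t$. Thus
\[
1-\mu\le\frac{174K}{c_0c_1t}\le\frac K{2t}\le\frac12 .
\]
Finally, $\log(1/\mu)\le2(1-\mu)$ for $\mu\in[1/2,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta=2^{-c_1t}$ and $\tau=2^{-4100t}$. Build a decision tree starting from $Q_n$. If a current subcube $F$ has a free coordinate $i$ with $b_i(A\cap F)>\theta$, split $F$ along $i$. Discard subcubes that miss $A$, and continue until no split is possible.

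Let $\Lambda$ be the leaf containing $X$, and put $K_F=K(A\cap F)$. Apply Lemma \ref{lem:split} at each internal node, weight it by the probability of reaching that node, and sum. The chain rule gives
\begin{equation}\label{eq:tree}
\frac\theta2H(\Lambda)+\E K_\Lambda\le K .
\end{equation}

If a leaf $F$ has $K_F\le t$, take $A\cap F$ as a single part, with subcube $F$. Lemma \ref{lem:small}, applied inside $F$, gives $\log(|F|/|A\cap F|)\le K_F/t$. If $K_F>t$, partition $A\cap F$ by Proposition \ref{prop:large}, applied inside $F$. By \eqref{eq:tree}, the resulting partition of $A$ satisfies
\[
\sum_jp_j\log\frac{|C_j|}{|A_j|}\le\frac{336K}t,\qquad
\sum_jp_j\log\frac1{p_j}\le\frac{2K}\theta+\frac{336K}\tau\le2^{O(t)}K .
\]
Two of the subcubes can meet only if they lie in the same leaf $F$ and $K_F>t$. Such leaves have total weight at most $K/t$, by \eqref{eq:tree} and Markov's inequality. Replacing $t$ by $336t$ completes the proof.
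\end{proof}

\section{Consequences and sharpness}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
Apply Theorem \ref{thm:main} with $t=1+4K/(\eps R)$, so that $K/t\le\eps R/4$. Discard the parts with $\log(|C_j|/|A_j|)>R$ and those with $\log(1/p_j)>4\cdot2^{ct}K/\eps$. By Markov's inequality, each class has weight at most $\eps/4$. The number $L$ of remaining parts satisfies $\log L\le4\cdot2^{ct}K/\eps$. Each of them has $|C_j|\le2^R|A_j|$, which gives the bounds on density and total size.

If $R=1$, also discard the parts in (c), which have weight at most $\eps/4$. The remaining subcubes are disjoint and miss at most $3\eps|A|/4$ points of $A$. Since $y-1\le\log y$ for $y\in[1,2]$, summing over the remaining parts gives
\[
\sum_j|C_j\setminus A_j|\le\sum_j|A_j|\log\frac{|C_j|}{|A_j|}\le\frac{\eps|A|}4 .
\]
This proves \eqref{eq:old}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KKE}]
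Let $D=\log(1/\mu)$. Apply Theorem \ref{thm:main} with $K=MD$ and $t=2M/(\eps\delta)$. By Markov's inequality, parts of total weight at least $1-\eps$ satisfy both
\[
\log\frac{|C_j|}{|A_j|}\le\delta D\qquad\text{and}\qquad\log\frac1{p_j}\le\frac{2\cdot2^{ct}MD}\eps .
\]
The first inequality gives the bounds on density and total measure. The second gives the bound on codimension, since $\codim C_j\le n-\log|A_j|=D+\log(1/p_j)$.

Taking $\eps=\delta=1/2$ gives a subcube of codimension at most $2^{O(M)}D$ in which $A$ has density at least $\sqrt\mu$. The isoperimetric inequality for the complement of $A$ gives
\[
(1-\mu)\ln\frac1{1-\mu}\le M\mu\ln\frac1\mu\le M(1-\mu).
\]
So $\mu\le1-e^{-M}$, and therefore $\sqrt\mu\ge(1+e^{-M}/2)\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:biased}]
We use the standard reduction to the uniform measure (cf.\ \cite{BKKKL}). First let $p$ be a multiple of $2^{-k}$. Identify $Q_k$ with the multiples of $2^{-k}$ in $[0,1)$ by binary expansion, and let $T=\{y:y<p\}$. The lower endpoint of a boundary edge of $T$ in direction $j$ lies in $[p-2^{-j},p)\cap[0,p)$. Hence
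\[
2^{-k}|\partial T|\le\sum_{j\ge1}\min(p,2^{-j})\le3p\log(1/p).
\]
Map $(Q_k)^n$ to $Q_n$ by setting $x_i=1$ exactly when the $i$th block lies in $T$. The preimage $A'$ of $A$ has density $\mu$, and
\[
2^{-kn}|\partial A'|=2^{-k}|\partial T|\,I_p(A)\le3M\mu\log(1/\mu).
\]
By Corollary \ref{cor:KKE} and its proof, $\mu\le1-e^{-3M}$, and $A'$ has density at least $\mu^\delta$ in a subcube of codimension $r\le2^{O(M/\delta)}\log(1/\mu)$. This subcube constrains at most $r$ blocks. The density of $A'$ in it is therefore an average of the numbers $\mu_p(A\mid C)$, over subcubes $C$ that fix the corresponding coordinates. One such $C$ is as required.

For general $p$, take dyadic $p'\le1/2$ tending to $p$. For $p'$ close enough to $p$, the hypothesis holds with $2M$ in place of $M$. Some subcube of $Q_n$ works for infinitely many $p'$, and we pass to the limit. Finally, if $A$ is increasing, changing the fixed values of $C$ to $1$ cannot decrease $\mu_p(A\mid C)$.
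\end{proof}

As in \cite{KL}, sharpness comes from the dual of the tribes example of Ben-Or and Linial \cite{BL}. We let the number of tribes vary independently of their size.

\begin{prop}\label{prop:sharp}
Let $k\ge3$ and $N\ge1$ be integers. Let $B$ be $Q_k$ with one point removed, and let $A=B^N\subseteq Q_{kN}$. Then $K(A)=NK(B)$ and $0<K(B)<1$. Every partition that satisfies Theorem \ref{thm:main}(a) with $K=K(A)$ and $t=2k$ has
\[
\sum_jp_j\log\frac1{p_j}\ge\frac{2^{t/2}-1}{2t}\,K(A).
\]
\end{prop}

\begin{proof}
Let $d=-\log(1-2^{-k})$. Then
\[
\frac1{2^k-1}\le d\le\frac{\log e}{2^k-1}\le\frac14,\qquad K(B)=\frac k{2^k-1}-d\in(0,1).
\]
By \eqref{eq:K} the excess is additive over products. So $K(A)=NK(B)\le Nk/(2^k-1)$, and $K(A)/t\le Nd/2$.

A subcube $C_j$ leaves at least $N-\codim C_j$ of the $N$ blocks unconstrained. Hence
\[
\log\frac{|C_j|}{|A_j|}\ge\log\frac{|C_j|}{|A\cap C_j|}\ge(N-\codim C_j)\,d ,
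\]
and (a) forces $\sum_jp_j\codim C_j\ge N/2$. Also $\log(1/p_j)\ge\log(|A|/|C_j|)=\codim C_j-Nd$. The entropy of the partition is therefore at least $N/4\ge(2^k-1)K(A)/(4k)$.
\end{proof}

The same sets show that the form of the bound in Corollary \ref{cor:cover} is optimal for fixed $\eps$. Take $R=Nd/2$, so that $K(A)/R\le2k$. Every subcube in which $A$ has density at least $2^{-R}$ has codimension at least $N/2$, and so has at most $2^{-N/4}|A|$ points. Hence
\[
\log L\ge\frac{2^k-1}{4k}\,K(A)+\log(1-\eps).
\]

\end{document}
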